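\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\AI}{\mathcal{A}}
\newcommand{\RI}{\mathcal{R}}
\newcommand{\rest}{\llcorner}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\smallskip\noindent{\em Step #1}.}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}
\title[The sharp-interface limit of multiwell energies]{On the sharp-interface limit of multiwell energies in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study frame-indifferent energies such as $\int_\Omega \ep^{-1}\dist^2(Du,K)+\ep|D^2u|^2$, where $\Omega\subset\R^2$ is a Lipschitz domain and $K=\cup_{i=1}^m SO(2)A_i$. We prove that they $\Gamma$-converge, as $\ep\to0$, to a surface energy whose density is given by a periodic cell formula. The number of wells is arbitrary, and the only condition on the matrices $A_i$ is that their determinants are positive. In particular we allow junctions of interfaces, wetting by intermediate phases, and wells for which the multiwell Liouville theorem fails. Convergence was known for $m=2$ on star-shaped domains. It is new for $m\ge3$, and the cell formula is new also for $m=2$.
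\end{abstract}

\maketitle

\section{Introduction}

By a classical theorem going back to Liouville, a map whose gradient lies everywhere in $SO(n)$ is a rigid motion. Friesecke, James and M\"uller \cite{FJM} made this quantitative: for every bounded connected Lipschitz domain $U\subset\R^n$ and every $v\in H^1(U;\R^n)$,
\begin{equation}\label{FJM}
\min_{R\in SO(n)}\int_U|Dv-R|^2\le C(U)\int_U\dist^2(Dv,SO(n)).
\end{equation}
For a crystal that undergoes a solid-solid phase transition, $SO(n)$ is replaced by a union of wells $K=\cup_{i=1}^mSO(n)A_i$, see \cite{BJ}, and \eqref{FJM} fails as soon as two wells are rank-one connected. The multiwell Liouville theorems of Lorent \cite{L}, Conti and Schweizer \cite{CS}, Jerrard and Lorent \cite{JL}, and Chermisi and Conti \cite{CC} recover part of it for maps of small surface energy, under algebraic conditions on the wells.

A principal use of such estimates is the derivation of sharp-interface models from diffuse ones. Conti and Schweizer carried this out for two wells in the plane. For order parameters that need not be gradients, the corresponding result has long been known for any number of wells \cite{M,B}. For deformation gradients it has, as far as we know, remained open when $m\ge3$, even in the plane and even without frame indifference. We settle the planar problem here, with no condition on the relative position of the wells.

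Let $K=\cup_{i=1}^mSO(2)A_i$ be a union of distinct wells with $\det A_i>0$, and write $d(M)=\dist(M,K)$. Let $W:\R^{2\times2}\times\R^{2\times2\times2}\to[0,\infty)$ be continuous, with $W(RM,RH)=W(M,H)$ for $R\in SO(2)$ and
\begin{equation}\label{growth}
C^{-1}\big(d^2(M)+|H|^2\big)\le W(M,H)\le C\big(d^2(M)+|H|^2\big).
\end{equation}
We consider
\[
E_\ep(u;U)=\frac1\ep\int_UW(Du,\ep D^2u)\,dx .
\]
The standard example is $\int_U\ep^{-1}W_0(Du)+\ep|D^2u|^2$.

A {\em twin} is a triple $T=(F^+,F^-,\nu)$ with $F^\pm\in K$, $|\nu|=1$ and $F^+-F^-=a\otimes\nu\ne0$. We set $u_T(x)=F^\pm x$ for $\pm x\cdot\nu\ge0$. The matrices $F^\pm$ lie in different wells, since a nontrivial rotation of the plane fixes no nonzero vector. Also, $\nu^\perp$ is a zero of the nonzero quadratic form $|F^+v|^2-|F^-v|^2$. Thus there are finitely many twins, up to multiplying $F^\pm$ on the left by a common rotation. Define
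\begin{equation}\label{cell}
\sigma(T)=\inf\ \frac1L\int_{\{0<x\cdot\nu^\perp<L\}}W(Dw,D^2w)\,dx,
\end{equation}
where the infimum is over $L>0$ and $w\in H^2_{loc}(\R^2;\R^2)$ such that $Dw$ is $L$-periodic in the direction $\nu^\perp$ and equals $F^\pm$ when $\pm x\cdot\nu$ is large.

Let $\AI(\Omega)$ be the set of $u\in H^1(\Omega;\R^2)$ with $Du\in BV(\Omega;K)$. At each point $x$ of the jump set $J$ of $Du$, the two traces and the normal form a twin $T(x)$. We put
\[
E_0(u)=\int_J\sigma(T(x))\,d\HH^1\quad\mbox{ for }u\in\AI(\Omega),\qquad E_0(u)=+\infty\quad\mbox{ otherwise}.
\]
Our main result is the following.

\begin{theorem}\label{T1}
Let $K$ and $W$ be as above, and let $\Omega\subset\R^2$ be a bounded connected Lipschitz domain. Let $\ep_j\to0$ and $u_j\in H^2(\Omega;\R^2)$.
\begin{itemize}
\item[(i)] If $E_{\ep_j}(u_j;\Omega)$ is bounded then, after subtracting constants, a subsequence of $u_j$ converges in $H^1$ to an element of $\AI(\Omega)$.
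\item[(ii)] If $u_j\to u$ in $L^1$, then $\liminf_jE_{\ep_j}(u_j;\Omega)\ge E_0(u)$.
\item[(iii)] For every $u\in\AI(\Omega)$ there are $u^\ep\in H^2(\Omega;\R^2)$ such that $u^\ep\to u$ in $H^1$ and $E_\ep(u^\ep;\Omega)\to E_0(u)$ as $\ep\to0$.
\end{itemize}
\end{theorem}

Three things change when $m\ge3$. First, interfaces can meet, so an optimal transition layer has to be terminated at its ends, and not only above and below. Second, an interface can be {\em wetted}: it may be cheaper to pass from $F^-$ to $F^+$ through a pattern of other phases, whose thickness can be anything between $\ep$ and $1$. Third, the multiwell Liouville theorem is false in general.

\begin{remark}
For the energy $E_\ep$, the theorem of \cite{JL} implies that if the energy is small, then the minority phases have area $O(\ep^{1/2})$ in interior subdomains. This can fail for three wells. Take $A_1=Id$, $A_{2,3}=Id\pm e_1\otimes e_2$ and $u(x)=x+(h\zeta(x_1)-|x_2|)^+e_1$, where $\zeta\ge0$ is a smooth bump supported in an interval of length $b$. After mollification at scale $\ep=h^{5/2}$ the energy is at most $Cb+o(1)$, by Lemma \ref{L.moll}(ii) below, while the minority phases have area of order $\ep^{2/5}$. With more wells there can even be stress-free inclusions, see \cite{JL,CKZ}.
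\end{remark}

\begin{remark}
Theorem \ref{T1} also holds without frame indifference, for $u:\Omega\to\R^N$ and any finite set $K\subset\R^{N\times2}$. The form of the wells enters only through the finiteness of the set of twins, the use of \eqref{FJM} in Lemma \ref{L.maj}, the absence of a diffuse part in \eqref{jump}, and Lemma \ref{L.sharp}. For finite $K$ the first three are immediate. The last follows by integrating $Du$ along segments contained in the majority phase.
\end{remark}

The first $\Gamma$-convergence theorem for gradients is due to Conti, Fonseca and Leoni \cite{CFL}, for $K$ consisting of two matrices. They obtained \eqref{cell} under a symmetry assumption, and they showed that optimal profiles need not be one-dimensional. See \cite{De} for a planar result without that symmetry, and \cite{DDFS} for two space-dependent wells. Conti and Schweizer \cite{CS} treated two frame-indifferent wells on strictly star-shaped planar domains, with the surface tension $\sigma_*$ defined in \eqref{lower} below. Davoli and Friedrich \cite{DF} treated two wells in higher dimensions, with an additional anisotropic penalization.

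For an arbitrary number of wells, compactness and the structure of limits are understood; see \cite{KLLR} for a discrete model, and \cite{DM} for the original two-well structure theorem. Poliakovsky \cite{P1,P2} proved, for a very general class of singular perturbations, an upper bound with density $\sigma$ and a lower bound with density $\sigma_*$. He asked whether the two agree, and noted that this was unknown even in the setting of \cite{CS}. Our contribution is the proof that they do agree for all planar multiwell energies. The argument is two-dimensional, and we make no claim about $n\ge3$.

\subsection{Ingredients in the proof}

Fix a smooth radial mollifier $\rho\ge0$ supported in the open unit disc, and write $v_t=v*t^{-2}\rho(\cdot/t)$. For an open set $U$ let
\[
\Lambda_t(v;U)=\inf\{E_t(v_t+\psi;U):\psi\in C_c^\infty(U;\R^2)\}.
\]
Let $Q_\nu$ be the open unit square centered at $0$ with a side normal to $\nu$. We define
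\begin{align}
\sigma_*(T)&=\inf\Big\{\liminf_jE_{\ep_j}(u_j;Q_\nu):\ \ep_j\to0,\ u_j\to u_T\mbox{ in }L^1(Q_\nu)\Big\},\label{lower}\\
\sigma^*(T)&=\inf_{L>0}\ L^{-1}\Lambda_1\big(u_T;\{0<x\cdot\nu^\perp<L\}\big).\label{upper}
\end{align}
By rescaling a competitor in \eqref{cell}, and by repeating a competitor in \eqref{upper} periodically, one sees that $\sigma_*\le\sigma\le\sigma^*<\infty$. In Section \ref{S.bounds} we prove compactness, the positivity of $\sigma_*$, a lower bound with density $\sigma_*$ and an upper bound with density $\sigma^*$. The rest of the paper is devoted to the inequality
\begin{equation}\label{goal}
\sigma^*(T)\le\sigma_*(T)\quad\mbox{ for every twin }T.
\end{equation}

We must cut a piece out of an optimal sequence for \eqref{lower} and give it the boundary values of $u_T$. In Section \ref{S.close} we do this along the boundary of a rectangle that crosses the interface at two points, above and below which there is little energy. The idea of cutting along a well-chosen curve, at a cost measured by an $H^{1/2}$-type norm, comes from \cite{CS}. In place of a Liouville theorem we use an estimate of Jerrard and Lorent \cite{JL} that holds for arbitrary wells. It gives sharp $L^\infty$ control of $u$, but only on a large subset of a disc. We apply it at every scale along the curve.

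If the layer has thickness $\ell$ at the two crossing points, the cut costs at least about $\ell^2/\ep$. This can far exceed the whole energy when the interface is wetted. In Section \ref{S.coarse} we therefore replace $\ep$ by a parameter $t$ with $\ep\ll t\ll\ell$, which makes the cut cheap, and we rebuild every interface visible at scale $\ell$ at the price $\sigma^*$. For one particular twin, chosen in the next subsection, this shows that wetting has a strictly positive cost; see Section \ref{S.wet}. Finally, in Section \ref{S.proof}, a stopping-time argument produces a nearly optimal rectangle with $\ell$ comparable to $\ep$.

\subsection{The extremal twin}

If there are no twins then \eqref{goal} is vacuous. Otherwise let $\underline k>0$ and $\bar k$ be the least and the greatest value of $\sigma_*$. For $0<s<\underline k$ define
\begin{equation}\label{lambda}
\lambda=\max_{T}\frac{\sigma^*(T)}{\sigma_*(T)-s},
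\end{equation}
and call a twin {\em $s$-extremal} if it attains the maximum.

\begin{lemma}\label{L.red}
If $\sigma^*(T)\le\sigma_*(T)$ whenever $T$ is $s$-extremal for some $s\in(0,\underline k)$, then \eqref{goal} holds.
\end{lemma}

\begin{proof}
The hypothesis gives $\lambda\le\underline k/(\underline k-s)$, and $\sigma^*\le\lambda\sigma_*$ for all twins. Let $s\to0$.
\end{proof}

The following formal computation, which is not used in the proofs, explains the definition. Suppose that a unit length of an optimal interface for an extremal $T$ is resolved, at some scale, into a network $J$ of twins. Then $\int_J\sigma_*\le\sigma_*(T)$. If the network can be used as a competitor in \eqref{upper}, then
\[
\lambda(\sigma_*(T)-s)=\sigma^*(T)\le\int_J\sigma^*\le\lambda\int_J(\sigma_*-s)\le\lambda\big(\sigma_*(T)-s\HH^1(J)\big).
\]
So $\HH^1(J)\le1$, and the network is a single straight interface.

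\section{Preliminaries}

\subsection{Some notation}

We write $U^t$ for the open $t$-neighborhood of a set $U$, and $|U|$ for its Lebesgue measure. Constants $C$ depend only on $K$, $W$ and $\rho$ unless we say otherwise. Since $E_\ep$ is continuous on $H^2$, the maps in Theorem \ref{T1}(i), (ii) and in \eqref{lower} may be taken smooth up to the boundary, and we always do so. Given such a map $u$ and $\ep>0$, we write
\[
\mu=E_\ep(u;\cdot)
\]
for its energy measure, extended by zero outside the domain of $u$. Replacing $u$ by $r^{-1}u(x_0+r\,\cdot)$ and $\ep$ by $\ep/r$ divides energies by $r$.

Fix $\delta_0>0$ smaller than one eighth of the distance between any two wells, and so small that $\det M\ge C^{-1}$ when $d(M)\le2\delta_0$. Let $f_i:\R^{2\times2}\to[0,1]$ be smooth, equal to $1$ within distance $\delta_0$ of $SO(2)A_i$, and equal to $0$ beyond distance $2\delta_0$. Then
\begin{equation}\label{fi}
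|D(f_i(Du))|\,dx\le C\,d(Du)|D^2u|\,dx\le C\mu,\qquad |f_i(M')-f_i(M)|\le C|M'-M|^2\ \mbox{ if }M\in K.
\end{equation}

Two properties of $\Lambda_t$ follow from its definition. If $U_\alpha$ are finitely many disjoint open subsets of $U$, then
\begin{equation}\label{subadd}
\Lambda_t(v;U)\le\sum_\alpha\Lambda_t(v;U_\alpha)+E_t\big(v_t;U\setminus\cup_\alpha U_\alpha\big).
\end{equation}
Also, for fixed $t$ and bounded $U$, the functional $\Lambda_t(\cdot\,;U)$ is an infimum of continuous functionals on $L^1(U^t)$, and hence is upper semicontinuous.

\subsection{The majority phase}

\begin{lemma}\label{L.maj}
Let $B$ be a disc or a square of diameter $r$, and let $u$ be smooth on $\bar B$. There are an index $i$, a matrix $M\in SO(2)A_i$ and an open set $U\subset B$ with $B\cap\partial U$ smooth, such that $\dist(Du,SO(2)A_i)=d(Du)\le2\delta_0$ on $U$, $\HH^1(B\cap\partial U)\le C\mu(B)$, and
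\begin{equation}\label{rough}
|B\setminus U|+\int_B|Du-M|^2\le C\big(\ep\mu(B)+\min\{\mu(B)^2,r^2\}\big)\le C(\ep+r)\mu(B).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{fi}, the coarea formula and Sard's theorem, there are $t_i\in(0,1)$ such that the disjoint sets $U_i=\{f_i(Du)>t_i\}$ have smooth relative boundaries of length at most $C\mu(B)$. They cover $B$ except for a subset of $\{d(Du)>\delta_0\}$, which has measure at most $C\ep\mu(B)$. By the relative isoperimetric inequality, $\min\{|U_i|,|B\setminus U_i|\}\le C\mu(B)^2$ for each $i$. So either $|B\setminus U_i|\le C\mu(B)^2$ for some $i$, or $|B|\le C(\mu(B)^2+\ep\mu(B))$. In both cases some $U=U_i$ satisfies the bound on $|B\setminus U|$. Finally
\[
\int_B\dist^2(Du,SO(2)A_i)\le C\ep\mu(B)+C|B\setminus U|,
\]
and we apply \eqref{FJM} to $u(A_i^{-1}\cdot)$.
\end{proof}

The next lemma is a scale-invariant form of the proposition of \cite{JL} on sharp $L^\infty$ control on a large subset. We need the exact dependence on the energy, so we include a proof in the Appendix.

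\begin{lemma}\label{L.sharp}
There is $\eta_0>0$ with the following property. Let $u$ be smooth on the closure of $B=B_r(x)$, and suppose that $\ep\le r$ and $\mu(B)\le\eta_0r$. Then there is an affine map $l_B$ with $Dl_B\in K$ such that
\begin{gather}
|u-l_B|\le C(\ep\mu(B))^{1/2}\quad\mbox{ on $B$ outside a set of measure at most }|B|/100,\label{sharp1}\\
\int_B|Du-Dl_B|^2+r^{-2}|u-l_B|^2\le Cr\mu(B).\label{sharp2}
\end{gather}
\end{lemma}

We call a disc {\em quiet} if it satisfies these hypotheses. Two quiet discs $B=B_r(x)$ and $B'$ are {\em adjacent} if $|B\cap B'|\ge\frac1{20}\max\{|B|,|B'|\}$. In that case the estimates \eqref{sharp1} for $B$ and $B'$ hold simultaneously on a fixed fraction of $B$. Since $l_B-l_{B'}$ is affine, it follows that
\begin{equation}\label{adj}
|l_B(x)-l_{B'}(x)|+r|Dl_B-Dl_{B'}|\le C(\ep\mu(B\cup B'))^{1/2}.
\end{equation}

\subsection{Mollification}

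\begin{lemma}\label{L.moll}
{\rm(i)} If $u$ is smooth on $U^t$ and $t\ge\ep$, then $E_t(u_t;U)\le C\mu(U^t)$.

{\rm(ii)} If $v\in H^1(U^t;\R^2)$ and $Z\in BV(U^t;K)$, then
\[
E_t(v_t;U)\le C|DZ|(U^t)+\frac Ct\int_{U^t}|Dv-Z|^2.
\]

{\rm(iii)} If $\RI$ is a rectangle and $u$ is smooth on $\RI^{2\ep}$, then $\Lambda_\ep(u;\RI)\le\mu(\RI)+C\mu((\partial\RI)^{2\ep})$.
\end{lemma}

\begin{proof}
For every $M\in K$, \eqref{growth} gives
\begin{equation}\label{pointwise}
W(Dv_t,tD^2v_t)(x)\le Ct^{-2}\int_{B_t(x)}|Dv-M|^2.
\end{equation}
For (i) we choose $M$ by Lemma \ref{L.maj} and integrate in $x$. For (ii) we use instead
\[
\min_{M\in K}\int_{B_t(x)}|Z-M|^2\le Ct|DZ|(B_t(x)),
\]
which follows from the Poincar\'e inequality and the boundedness of $K$.

For (iii), take $\zeta\in C_c^\infty(\RI)$ equal to $1$ on $\RI\setminus(\partial\RI)^\ep$, with $|D^k\zeta|\le C\ep^{-k}$, and use the competitor
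\[
u_\ep+\zeta(u-u_\ep)=u-(1-\zeta)(u-u_\ep).
\]
Since $\rho$ is radial, Taylor's formula gives
\[
\|D^k(u-u_\ep)\|_{L^2((\partial\RI)^\ep)}\le C\ep^{2-k}\|D^2u\|_{L^2((\partial\RI)^{2\ep})}\qquad\mbox{for }k=0,1,2.
\]
The claim now follows from \eqref{growth}.
\end{proof}

\section{Compactness and two bounds}\label{S.bounds}

The results of this section are essentially known; compare \cite{DM,CS,KLLR,P1,P2}. We prove them in the form needed later.

First let $u\in\AI(\Omega)$. The $BV$ function $Du^TDu$ takes finitely many values, so its derivative has no diffuse part. By the chain rule \cite[Theorem 3.96]{AFP}, the measures $\partial_iu\cdot(D_{jk}u)^{\rm diff}$ are antisymmetric in $i,j$. They are also symmetric in $j,k$, and hence vanish. Since $Du$ is invertible, $D^2u$ has no diffuse part, and therefore
\begin{equation}\label{jump}
C^{-1}\HH^1\rest J\le|D^2u|\le C\,\HH^1\rest J.
\end{equation}

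\begin{proposition}\label{P.bounds}
{\rm(i)} Theorem \ref{T1}(i) holds, and $\sigma_*>0$. If $\ep_j\to0$, $u_j\to u$ in $L^1(\Omega)$, and the energy measures $\mu_j$ are bounded and converge weakly to $\mu$, then $\mu\ge\sigma_*(T(x))\,\HH^1\rest J$.

{\rm(ii)} If $u\in\AI(\Omega)$ and $U\subset\subset\Omega$ is open, there are $\psi^t\in C_c^\infty(U)$, tending to $0$ in $H^1$, such that
\[
\limsup_{t\to0}E_t(u_t+\psi^t;U)\le\int_{J\cap U}\sigma^*(T(x))\,d\HH^1+C|D^2u|(\partial U).
\]

{\rm(iii)} If $u\in\AI(\Omega)$, there are $u^t\in H^2(\Omega;\R^2)$ such that $u^t\to u$ in $H^1$ and $\limsup_{t\to0}E_t(u^t;\Omega)\le\int_J\sigma^*(T(x))\,d\HH^1$.
\end{proposition}

\begin{proof}
{\em Step 1}. Let $E_{\ep_j}(u_j;\Omega)$ be bounded. Then $d(Du_j)\to0$ in $L^2$, so $|Du_j|^2$ is equi-integrable. If $U\subset\subset\Omega$ and $t$ is small, we cover $U$ by discs of radius $t$ with bounded overlap and apply \eqref{rough} on their doubles. This gives
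\[
\int_U|Du_j-(Du_j)_t|^2\le C(t+\ep_j)\mu_j(\Omega).
\]
Thus $Du_j$ is precompact in $L^2(\Omega)$, and any limit $Du$ takes values in $K$. We may assume $\mu_j\rightharpoonup\mu$. By the first inequality in \eqref{rough},
\[
|D^2(u_j)_t|(x)\le Ct^{-2}\big(\mu_j(B_t(x))^2+\ep_j\mu_j(\Omega)\big)^{1/2}.
\]
Letting $j\to\infty$ and then $t\to0$, we get $|D^2u|\le C\mu$. Hence $u\in\AI(\Omega)$, and $\sigma_*>0$ by \eqref{jump}.

For the lower bound we use the blow-up method of \cite{FM}. At $\HH^1$-a.e. $x\in J$, the density of $\mu$ with respect to $\HH^1\rest J$ equals $\lim_{r\to0}\mu(x+rQ_{\nu(x)})/r$, and $r^{-1}(u(x+r\,\cdot)-u(x))\to u_{T(x)}$. Choose $r_n\to0$ such that $\mu$ does not charge the boundaries of these squares, and then let $j_n\to\infty$ fast enough. The rescalings of $u_{j_n}$ by $r_n$ are admissible in \eqref{lower}. So the density is at least $\sigma_*(T(x))$, which proves (i).

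\step2 Fix $\tau>0$. By repeating a nearly optimal competitor in \eqref{upper}, we find $N>1/\tau$ and, for each twin $T$, a map $\psi_T\in C_c^\infty(NQ_\nu)$ with
\[
E_1((u_T)_1+\psi_T;NQ_\nu)\le(\sigma^*(T)+\tau)N.
\]
We choose these so that rotating $T$ rotates $\psi_T$.

By rectifiability and Egorov's theorem, there are finitely many disjoint compact sets $J_\alpha\subset J\cap U$, covering $J\cap U$ up to length $\tau$, with the following properties. On $J_\alpha$ the twin is constant up to rotation, with normal $\nu_\alpha$. The projection of $J_\alpha$ to the line $\R\nu_\alpha^\perp$ is injective and preserves length. Finally, for all small $t$ and all $x\in J_\alpha$,
\begin{gather*}
E_t\Big(u_t+t\psi_{T(x)}\Big(\frac{\cdot-x}t\Big);\,x+NtQ_{\nu_\alpha}\Big)\le(\sigma^*(T(x))+2\tau)Nt,\\
\HH^1\big(J\cap(x+(N-2)tQ_{\nu_\alpha})\big)\ge(1-3\tau)Nt.
\end{gather*}
Proceeding from left to right, select $\lfloor\HH^1(J_\alpha)/(Nt)\rfloor$ points $x\in J_\alpha$ whose projections are at least $Nt$ apart. For small $t$, all the resulting squares $x+NtQ_{\nu_\alpha}$ are disjoint and contained in $U$. Let $\psi^t$ be the sum of the corresponding correctors. It tends to $0$ in $H^1$.

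The energy in the squares is at most $\int_{J\cap U}(\sigma^*+2\tau)$. By Lemma \ref{L.moll}(ii) with $Z=Du$, and by \eqref{jump}, the energy in the rest of $U$ is at most
\[
C\Big(\HH^1(J\cap U^t)-(1-3\tau)\big(\HH^1(J\cap U)-\tau\big)\Big)+o(1).
\]
A diagonal argument as $\tau\to0$ gives (ii).

\step3 Choose $U\subset\subset\Omega$ with $|D^2u|(\Omega\setminus U)\le\tau$. By patching together the inward directions of the local Lipschitz graphs of $\partial\Omega$, we obtain a smooth compactly supported vector field $\xi$ that vanishes near $\bar U$ and satisfies $\dist(x+t\xi(x),\R^2\setminus\Omega)>t$ for $x\in\Omega$ and small $t$. Let $u^t=(u_t+\psi^t)\circ(id+t\xi)$. On $U$ we use (ii). By \eqref{growth} and Lemma \ref{L.moll}(ii),
\[
E_t(u^t;\Omega\setminus U)\le C|D^2u|\big(\Omega\cap(\Omega\setminus U)^t\big)+O(t)\le C\tau+o(1).
\]
Also $u^t\to u$ in $L^2$, and hence in $H^1$ by (i). Another diagonal argument gives (iii).
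\end{proof}

\section{Closing a window}\label{S.close}

Fix a twin $T$. After rotating the reference configuration we may assume that $\nu=e_2$, so that $F^+-F^-=a\otimes e_2$. In this section $u$ is smooth on the closure of $Q^*=(-1000,1000)^2$, and
\[
\theta=\|Du-Du_T\|_{L^2(Q^*)}+\mu(\{|x_2|>1\})^{1/2}.
\]
Let $\eta>0$ be a parameter, smaller than a constant that depends only on $K$, $W$ and $\rho$. Constants $C$ do not depend on $\eta$. For $p\in\R^2$ and $r>0$ let
\[
V(p,r)=\{x:|x_1-p_1|<r,\ |x_2-p_2|>10r\}.
\]
We say that $(p,r)$ is {\em clear} if
\begin{equation}\label{clear}
\mu(V(p,r))\le\eta r\quad\mbox{ and }\quad\mu(\{|x_1-p_1|<r\})\le r/\eta,
\end{equation}
and that $p$ is {\em $\ell$-clear} if $(p,r)$ is clear for all $r\ge\ell$. An {\em $\ell$-window} is a pair of $\ell$-clear points $p,q\in[-1,1]^2$ with $p_1<q_1$. For a window we always write
\[
L=q_1-p_1,\quad I=(p_1,q_1),\quad S=I\times\R,\quad\Delta=\eta\ep L+\theta^2L^2+\ell^2\log(L/\ell).
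\]
No structure is assumed for the interface between $p$ and $q$.

\begin{proposition}\label{P.close}
There is a constant $c_0>0$ with the following property. Let $0<\gamma\le\frac12$, and consider an $\ell$-window with $\ep\le\eta\ell$ and $\theta+(\ell/L)^{1/2}\le c_0\gamma$. Then there is a rectangle $\RI=I\times(h^-,h^+)$, independent of $\gamma$, with $30L\le\pm(h^\pm-p_2)\le40L$, such that
\begin{align*}
(i)\quad&\mu((\partial\RI)^{10\ell})\le C\ell/\eta,\\
(ii)\quad&\int_{(I\times\{h^\pm\})^{\ell/2}}|Du-F^\pm|^2\le C\Delta,\\
(iii)\quad&\sigma^*(T)L\le\Lambda_t(u;\RI)+C\gamma L+\frac{C\Delta}{\gamma^2t}\quad\mbox{ for }0<t\le\ell/4.
\end{align*}
\end{proposition}

\begin{proof}
Put $\omega(r)=\ell+\theta r+(\eta\ep r)^{1/2}$. Then $\omega(r)/r$ is decreasing, $\omega(L)\le2c_0\gamma L$, and $\omega(L)^2\le C\Delta$.

\step1 We first follow $u$ above and below $p$. Let $\bar u_p$ be the mean of $u$ over $B_{200\ell}(p)$. By \eqref{clear} and $\ep\le\eta\ell$, we have $\int_{B_{200\ell}(p)}d^2(Du)\le C\ell^2$. Hence
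\begin{equation}\label{core}
\int_{B_{200\ell}(p)}|Du|^2+\ell^{-2}|u-\bar u_p|^2\le C\ell^2.
\end{equation}
For $\ell\le r\le4$, the disc $B^\pm(p,r)=B_r(p\pm100re_2)$ lies in $V(p,r)$. So it has mass at most $\eta r$ and is quiet. We claim that its affine map $l$ satisfies
\begin{equation}\label{chain}
|Dl-F^\pm|\le C\big(\theta+(\eta\ep/r)^{1/2}\big),\qquad|l(p)-\bar u_p|\le C\omega(r).
\end{equation}
The first inequality holds for $r=4$, by \eqref{sharp2} and the definition of $\theta$. The second holds for $r=\ell$, by \eqref{sharp2} and \eqref{core}. Two of these discs on the same side of $p$, with radii in $[r,2r]$, are joined by a bounded number of successively adjacent ones. By \eqref{adj}, the values of $Dl$ and $l(p)$ for the two discs differ by at most $C(\eta\ep/r)^{1/2}$ and $C(\eta\ep r)^{1/2}$ respectively. Summing geometric series gives \eqref{chain}. The same statements hold for $q$.

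For $r=|p-q|$, the discs $B^\pm(p,r)$ and $B^\pm(q,r)$ are adjacent. Therefore
\[
|\bar u_q-\bar u_p-F^\pm(q-p)|\le C\omega(r)\le C\omega(L)r/L
\]
for both signs. Subtract the two inequalities and use $r\le L+|q_2-p_2|$. If $c_0$ is small, we obtain $|q_2-p_2|\le C\omega(L)$. Define
\[
g(x)=(q_2-p_2)\frac{x_1-p_1}L,\qquad w(x)=\bar u_p+F^-(x-p)+a\,(x_2-p_2-g(x))^+ .
\]
The map $w$ is affine on each side of the line through $p$ and $q$, and $|Dw-F^\pm|\le C\omega(L)/L$ there. Let $c_p=\bar u_p-w(p)=0$ and $c_q=\bar u_q-w(q)$. Then $|c_q|\le C\omega(L)$.

\step2 We choose the rectangle. Since $\mu(V(p,2L))\le2\eta L$, the weak $(1,1)$ maximal inequality in the variable $x_2$ provides $h^\pm$ in the stated range with
\[
\mu\big(V(p,2L)\cap\{|x_2-h^\pm|<r\}\big)\le C\eta r\quad\mbox{ for all }r>0.
\]
Together with \eqref{clear}, this gives (i).

For $x\in\partial\RI$ let $s(x)=\dist(x,\{p,q\})\le50L$. In the rest of the proof, $r$ and $r'$ range over the numbers $2^i\ell\le L$, $i\ge0$. Call $(x,r)$ {\em outer} if $s(x)\ge100r$. By \eqref{clear} on the vertical sides, and by the choice of $h^\pm$ on the horizontal sides,
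\begin{equation}\label{tube}
\mu\Big(\bigcup\{B_r(x):x\in\partial\RI,\ (x,r)\mbox{ outer}\}\Big)\le C\eta r.
\end{equation}
In particular these discs are quiet. We denote their affine maps by $l_{x,r}$. None of the discs meets the line through $p$ and $q$. Define
\[
c(x,r)=l_{x,r}(x)-w(x)\quad\mbox{ if $(x,r)$ is outer}.
\]
Otherwise let $c(x,r)$ be $c_p$ or $c_q$, according to which of $p,q$ is nearer to $x$.

Suppose that $100r\le s(x)\le1000r$. A bounded chain of adjacent discs, each of mass at most $C\eta r$, joins $B_r(x)$ to a disc of Step 1 of comparable radius, attached to the nearer of $p,q$. So \eqref{chain} holds for $l_{x,r}$ and that point. It follows that
\begin{equation}\label{near}
|c(x,r)-c_p|\le C\omega(r)\quad\mbox{ if }s(x)=|x-p|\le1000r,
\end{equation}
and likewise for $q$.

For a general outer pair we double the radius until we reach this range, using \eqref{adj} each time. We obtain $|c(x,r)|\le C\omega(L)$ for all pairs, and for outer pairs
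\begin{equation}\label{tele}
|Dl_{x,r}-Dw(x)|\le C\frac{\omega(L)}L+C\Big(\frac{\eta\ep}{s(x)}\Big)^{1/2}+C\sum_{r\le r'\le s(x)/100}\frac{(\ep\mu(B_{r'}(x)))^{1/2}}{r'} .
\end{equation}

\step3 Let $X_r\subset\partial\RI$ be a finite set whose consecutive points are between $r/4$ and $r/2$ apart in arc length. For $r'\ge r$, any point of the plane lies in at most $Cr'/r$ of the discs $B_{r'}(x)$, $x\in X_r$. So \eqref{tube} gives
\[
\sum_{x\in X_r,\ (x,r')\ {\rm outer}}r^2\,\frac{\ep\mu(B_{r'}(x))}{r'^2}\le C\eta\ep r .
\]
There are at most $C\log(2L/r)$ such values of $r'$. Also $\sum r/s(x)\le C\log(2L/r)$, where the sum is over $x\in X_r$ with $(x,r)$ outer. Hence \eqref{tele} and Minkowski's inequality yield
\begin{equation}\label{rot}
\sum_r\ \sum_{x\in X_r,\ (x,r)\ {\rm outer}}r^2|Dl_{x,r}-Dw(x)|^2\le C\sum_r\Big(\frac rL\,\omega(L)^2+\eta\ep r\log^2\frac{2L}r\Big)\le C\Delta.
\end{equation}

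Call $(x,r)$ and $(x',r')$ {\em neighbors} if $x\in X_r$, $x'\in X_{r'}$, $r'\in\{r,2r\}$ and $|x-x'|\le r$. With $\varphi=u-w$, we claim that
\begin{equation}\label{trace}
\sum_{\rm neighbors}|c(x,r)-c(x',r')|^2+\sum_{x\in X_\ell}\int_{B_\ell(x)}\big(|D\varphi|^2+\ell^{-2}|\varphi-c(x,\ell)|^2\big)\le C\Delta.
\end{equation}

Consider the first sum. If $s(x)\ge300r$, both pairs are outer, their discs are adjacent, and
\[
|c(x,r)-c(x',r')|^2\le C\ep\mu(B_r(x)\cup B_{r'}(x'))+Cr^2|Dl_{x,r}-Dw(x)|^2.
\]
These terms add up to at most $C\Delta$, by \eqref{tube} and \eqref{rot}. For each $r$ there is a bounded number of other terms. Each is at most $C\omega(r)^2$ by \eqref{near}; note that $c_p$ and $c_q$ can both be involved only if $L\le Cr$. Since $\sum_r\omega(r)^2\le C\Delta$, the first sum is bounded as claimed.

In the second sum, an outer term is at most $C\ell\mu(B_\ell(x))+C\ell^2|Dl_{x,\ell}-Dw(x)|^2$ by \eqref{sharp2}, and we again use \eqref{tube} and \eqref{rot}. There is a bounded number of other terms, each at most $C\ell^2$ by \eqref{core}. This proves \eqref{trace}. The discs $B_\ell(x)$, $x\in X_\ell$, cover $(\partial\RI)^{\ell/2}$, so (ii) follows as well.

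\step4 We now make a Whitney extension of $\varphi$. The set $\RI^{\ell/2}$ and the sets
\[
\{y\in B_{4r}(x):r/4<\dist(y,\RI)<2r\},\qquad x\in X_r,
\]
cover $\RI^{L/2}$ with bounded overlap. Let $\vartheta_0$, $\vartheta_{x,r}$ be a subordinate partition of unity on $\RI^{L/2}$, with $|D\vartheta_0|\le C/\ell$ and $|D\vartheta_{x,r}|\le C/r$. Set
\[
\tilde\varphi=\vartheta_0\varphi+\sum_r\sum_{x\in X_r}\vartheta_{x,r}\,c(x,r).
\]
Then $\tilde\varphi=\varphi$ on $\RI^{\ell/4}$, and $|\tilde\varphi|\le C\omega(L)$ outside $\RI^{\ell/2}$. Two pairs whose sets intersect are joined by a bounded chain of neighbors. Since the gradients of the partition of unity sum to zero, \eqref{trace} implies
\[
\int_{O\cap\RI^{L/2}}|D\tilde\varphi|^2\le C\Delta,\qquad\mbox{where }O=(\R^2\setminus\RI)^{\ell/2}.
\]

Let $\zeta$ be a cutoff function equal to $1$ on $\RI^{\gamma L/2}$ and to $0$ outside $\RI^{\gamma L}$, with $|D\zeta|\le C/(\gamma L)$. Define
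\[
v(x)=\bar u_p+F^-(x-p)+a\,(x_2-p_2-\zeta g)^++\zeta\tilde\varphi,
\]
and let $Z=F^\pm$ according to the sign of $x_2-p_2-\zeta g$. Then $v=u$ on $\RI^{\ell/4}$, and $v=\bar u_p+u_T(\cdot-p)$ outside $\RI^{\gamma L}$. If $c_0$ is small, then $|D(\zeta g)|\le C\omega(L)/(\gamma L)\le\frac12$. Hence $\int_O|Dv-Z|^2\le C\Delta/\gamma^2$, and $Z$ jumps on a $1$-Lipschitz graph that coincides with the segment $[p,q]$ over $I$.

Let $\RI'$ be the rectangle obtained by moving each side of $\RI$ outward by $2\gamma L$, and let $t\le\ell/4$. Near $\partial\RI'$, the map $v_t$ agrees with the mollification of $\bar u_p+u_T(\cdot-p)$. So \eqref{upper} and scaling give $\Lambda_t(v;\RI')\ge\sigma^*(T)L$. On the other hand, \eqref{subadd} and Lemma \ref{L.moll}(ii) give
\[
\Lambda_t(v;\RI')\le\Lambda_t(u;\RI)+E_t(v_t;\RI'\setminus\RI)\le\Lambda_t(u;\RI)+C\gamma L+\frac{C\Delta}{\gamma^2t}.
\]
This proves (iii).
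\end{proof}

\section{Coarse graining}\label{S.coarse}

Fix $s\in(0,\underline k)$, let $\lambda$ be as in \eqref{lambda}, and put $c=\lambda s/\bar k\le\lambda$. Constants in this section may depend on $s$. Let $f$ be one of the functions $f_i$. Given a smooth map $u$ with energy measure $\mu$, we write $\chi=f(Du)$ and
\begin{equation}\label{Phi}
\Phi_t(U)=\Lambda_t(u;U)+\lambda s\int_U|D\chi_t|+c\int_U\big(\mu_t-\bar k|D\chi_t|\big)^+-\lambda\mu(U).
\end{equation}
The two integral terms add up to $c\int_U\max\{\mu_t,\bar k|D\chi_t|\}$. In this section and the next, $t$ ranges over $\{\frac14,\frac15,\frac16,\dots\}$.

\begin{proposition}\label{P.coarse}
Let $\ep_j\to0$ and $L_j\to\infty$. Let $\RI_j$ be rectangles with sides parallel to the axes, and let $u_j$ be smooth on $\RI_j^{10}$, with $\mu_j(\RI_j)=O(L_j)$ and $\mu_j((\partial\RI_j)^{10})=o(L_j)$. Then, along a subsequence, the corresponding functionals satisfy
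\[
\limsup_{t\to0}\ \limsup_{j\to\infty}\ L_j^{-1}\Phi_t^j(\RI_j)\le0.
\]
\end{proposition}

The point is that a single $t$, independent of $j$, serves for most of the unit squares in $\RI_j$. We obtain it by averaging over local limits, in the spirit of the Young measures on micropatterns of Alberti and M\"uller \cite{AM}.

\begin{proof}
For an open unit square $Q\subset\RI_j$ with sides parallel to the axes, let $3Q$ be the concentric square of side $3$, and set
\[
\Psi^j_t(Q)=\frac{\big(\Phi_t^j(Q)-C_1\mu_j((\partial Q)^t)\big)^+}{\mu_j(3Q)},
\]
where $C_1\ge c$ is a constant fixed below. We set $\Psi_t^j(Q)=0$ if $t<\ep_j$ or if $\mu_j(3Q)=0$; in the latter case $\Phi^j_t(Q)=0$. By Lemma \ref{L.moll}(i) and \eqref{fi}, $0\le\Psi^j_t\le C_2$ for some constant $C_2$.

\step1 We claim that every sequence of such squares $Q_j$, indexed by any subsequence, has a further subsequence along which
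\begin{equation}\label{null}
\lim_{t\to0}\ \limsup_{j\to\infty}\Psi_t^j(Q_j)=0.
\end{equation}
We may translate so that $Q_j=Q$, and assume that $m_j=\mu_j(3Q)$ converges in $[0,\infty]$.

Suppose first that the limit is $0$ or $\infty$. Apply \eqref{pointwise} and \eqref{fi} with the matrix $M$ that Lemma \ref{L.maj} provides for $3Q$. The first two terms of \eqref{Phi} are then at most $Ct^{-1}(\ep_jm_j+\min\{m_j^2,1\})$, which is $o(m_j)$ for fixed $t$. The last two terms add up to at most $c\mu_j(Q^t)-\lambda\mu_j(Q)\le c\mu_j((\partial Q)^t)$. So \eqref{null} holds.

Otherwise, by Proposition \ref{P.bounds}(i) we may assume that $u_j$, minus a constant, converges in $H^1(3Q)$ to some $u\in\AI(3Q)$, and that $\mu_j\rightharpoonup\mu\ge\sigma_*\HH^1\rest J$. The limit $\chi=f(Du)$ is a characteristic function with $|D\chi|\le\HH^1\rest J$. Let $\hat\mu$ be the least measure that dominates both $\mu$ and $\bar k\HH^1\rest J$. Then $\max\{\mu_t,\bar k|D\chi_t|\}\le\hat\mu_t$. By the upper semicontinuity of $\Lambda_t$,
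\[
\limsup_j\big(\Phi^j_t(Q)-C_1\mu_j((\partial Q)^t)\big)\le\Lambda_t(u;Q)+c\hat\mu(Q^t)-\lambda\mu(Q)-C_1\mu(\partial Q).
\]
Now let $t\to0$, using Proposition \ref{P.bounds}(ii) and the bound $|D^2u|+\hat\mu\le C\mu$. If $C_1$ is large enough, the terms on $\partial Q$ are absorbed, and the upper limit is at most
\[
\int_{J\cap Q}\sigma^*\,d\HH^1+c\hat\mu(Q)-\lambda\mu(Q).
\]
This is not positive. Indeed, write $\mu=\sigma_*\HH^1\rest J+\mu'$ with $\mu'\ge0$. Then $\hat\mu\le\bar k\HH^1\rest J+\mu'$, and by \eqref{lambda}
\[
\sigma^*\HH^1\rest J+c\hat\mu\le\big(\lambda(\sigma_*-s)+\lambda s\big)\HH^1\rest J+c\mu'\le\lambda\mu.
\]
This proves \eqref{null}.

\step2 Let $Q(x)$ be the unit square centered at $x$, and let $D_j=\{x:Q(x)\subset\RI_j\}$. We apply \eqref{subadd} to the squares of a unit grid that lie in $\RI_j$, and we bound the remainder by Lemma \ref{L.moll}(i) and \eqref{fi}. Averaging over translations of the grid gives, for $t\ge\ep_j$,
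\begin{equation}\label{avg}
\Phi_t^j(\RI_j)\le\int_{D_j}\Psi_t^j(Q(x))\,\mu_j(3Q(x))\,dx+Ct\,\mu_j(\RI_j^1)+C\mu_j((\partial\RI_j)^2).
\end{equation}

Let $P_j$ be the image of the measure $L_j^{-1}\mu_j(3Q(x))\,dx$ on $D_j$ under the Borel map $x\mapsto(\Psi_t^j(Q(x)))_t$. This map takes values in the compact metrizable space $\prod_t[0,C_2]$. The measures $P_j$ are bounded, so a subsequence converges weakly to some $P$. Each point $z=(z_t)_t$ in the support of $P$ is the limit of $(\Psi^j_t(Q_j))_t$ for some squares $Q_j$, along a subsequence. By Step 1, $z_t\to0$ as $t\to0$ for every such $z$. Dominated convergence gives
\[
\lim_{t\to0}\ \lim_{j\to\infty}\int z_t\,dP_j=\lim_{t\to0}\int z_t\,dP=0.
\]
The proposition follows on dividing \eqref{avg} by $L_j$.
\end{proof}

\section{Absence of wetting}\label{S.wet}

We return to the setting of Section \ref{S.close}. From now on $T$ is $s$-extremal and $k=\sigma_*(T)$, so that $\sigma^*(T)=\lambda(k-s)$. We show that in a nearly optimal $\ell$-window with $\ell\gg\ep$, most of the energy lies in a layer much thinner than $\ell$.

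\begin{proposition}\label{P.wet}
For every $\tau>0$ there is $M=M(\tau)$, depending also on $\eta$ and $s$, such that the following holds for every $u$, every $\ep$ and every $\ell$-window with
\begin{equation}\label{regime}
M\ep\le\ell\le L/M,\qquad M\theta^2L\le\ell.
\end{equation}
\begin{itemize}
\item[(i)] $\mu(S)\ge(k-\tau)L$.
\item[(ii)] If $\mu(S)\le(k+1/M)L$, there is a smooth function $y:I\to\R$ such that
\[
\int_I|y'|\le\tau L,\qquad|y-p_2|\le L/5,\qquad\mu\big(\{x\in S:|x_2-y(x_1)|>\tau\ell\}\big)\le\tau L.
\]
\end{itemize}
\end{proposition}

\begin{proof}
Suppose not. Then there is a sequence of maps and windows that satisfy \eqref{regime} with $M=j$, satisfy $\mu(S)\le(k+1/j)L$, and violate (i) or (ii). We omit the index $j$. By \eqref{regime}, $\theta\to0$ and $\Delta/(\ell L)\to0$, and Proposition \ref{P.close} applies with any fixed $\gamma$ once $j$ is large. Let $\RI$ be the rectangle it provides.

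We rescale so that $\ell=1$. Then $\ep\to0$, $L\to\infty$ and $\Delta/L\to0$, and $\mu((\partial\RI)^{10})$ is bounded. We pass to the subsequence given by Proposition \ref{P.coarse}, with $f$ the function associated with the well of $F^+$. Below, $o(L)$ denotes a quantity $X$ such that $\limsup_{t\to0}\limsup_{j\to\infty}|X|/L=0$.

\step1 Since $\gamma$ is arbitrary, Proposition \ref{P.close}(iii) gives $\Lambda_t(u;\RI)\ge\lambda(k-s)L-o(L)$. Proposition \ref{P.coarse} then implies
\[
\lambda s\Big(\int_\RI|D\chi_t|-L\Big)+c\int_\RI\big(\mu_t-\bar k|D\chi_t|\big)^++\lambda\big(kL-\mu(\RI)\big)\le o(L).
\]
Let $b(x_1)=1-\chi_t(x_1,h^+)+\chi_t(x_1,h^-)\ge0$. By Proposition \ref{P.close}(ii) and \eqref{fi}, $\int_Ib\le C\Delta/t=o(L)$. Moreover
\begin{equation}\label{vert}
\int_{h^-}^{h^+}|\partial_2\chi_t(x_1,x_2)|\,dx_2\ge1-b(x_1).
\end{equation}
So each of the three terms above is at least $-o(L)$, and hence each is $o(L)$:
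\begin{equation}\label{tight}
\int_\RI|D\chi_t|=L+o(L),\qquad\int_\RI\big(\mu_t-\bar k|D\chi_t|\big)^+=o(L),\qquad\mu(\RI)=kL+o(L).
\end{equation}
In particular (i) holds for large $j$, and $\int_\RI\mu_t=\mu(S)+o(L)$.

\step2 Define
\[
y(x_1)=h^-+\int_{h^-}^{h^+}(1-\chi_t(x_1,x_2))\,dx_2.
\]
We have $(\int_\RI|\partial_1\chi_t|)^2+(\int_\RI|\partial_2\chi_t|)^2\le(\int_\RI|D\chi_t|)^2$. So \eqref{vert} and \eqref{tight} give
\[
\int_I|y'|\le\int_\RI|\partial_1\chi_t|=o(L).
\]
Since $f$ takes only the values $0$ and $1$ on $K$, \eqref{fi} and \eqref{rough} give $\chi_t(1-\chi_t)(x)\le C\mu(B_t(x))/t$. Hence $\int_\RI\chi_t(1-\chi_t)\le Ct\mu(\RI^t)=o(L)$.

Fix a small $\beta>0$. Call $x_1\in I$ {\em good} if $\dist(x_1,\partial I)>1$, $b(x_1)\le\beta$, and
\[
\int_{x_1-1}^{x_1+1}|y'|\le\beta,\qquad\int_{h^-}^{h^+}|D\chi_t|\,dx_2\le1+\beta,\qquad\int_{h^-}^{h^+}\chi_t(1-\chi_t)\,dx_2\le\beta^2.
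\]
By \eqref{vert}, \eqref{tight} and Chebyshev's inequality, the remaining points of $I$ have measure $o(L)$.

Let $x_1$ be good, and choose $y_0$ with $\chi_t(x_1,y_0)=\frac12$. The negative variation of $\chi_t(x_1,\cdot)$ is at most $\beta$. So $\chi_t\ge\frac14$ above $y_0$ and $\chi_t\le\frac34$ below $y_0$, and therefore
\[
\int_{h^-}^{y_0}\chi_t\,dx_2+\int_{y_0}^{h^+}(1-\chi_t)\,dx_2\le4\beta^2.
\]
It follows that $|y(x_1)-y_0|\le4\beta^2\le\beta$. It also follows that, on $[h^-,h^+]\cap[y_0-\beta,y_0+\beta]$, the function $\chi_t(x_1,\cdot)$ takes a value at most $4\beta$ and a value at least $1-4\beta$. (If $y_0$ is within $\beta$ of $h^\pm$, we use $b(x_1)\le\beta$ here.) Thus, if
\[
Y=\{x\in\RI:x_1\mbox{ is good},\ |x_2-y(x_1)|\le2\beta\},
\]
then the integral of $|D\chi_t|$ over each nonempty vertical section of $Y$ is at least $1-8\beta$.

\step3 By Step 2 and \eqref{tight}, $\int_{\RI\setminus Y}|D\chi_t|\le8\beta L+o(L)$, and then $\int_{\RI\setminus Y}\mu_t\le8\bar k\beta L+o(L)$. Consequently
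\[
\mu(Y^t)\ge\int_Y\mu_t\ge\mu(S)-8\bar k\beta L-o(L).
\]
For $t\le\beta$ we have $Y^t\subset\{x\in S:|x_2-y(x_1)|\le4\beta\}$. Choose $\beta$ small, then $t$ small, and then $j$ large. We obtain the first and third inequalities in (ii).

For the second, let $Y_1=Y\cap\{x_1<p_1+L/200\}$. By \eqref{fi},
\[
\mu(Y_1^t)\ge C^{-1}\int_{Y_1}|D\chi_t|\ge C^{-1}L.
\]
Suppose that $|y-p_2|>L/5$ at some point. Since $\int_I|y'|=o(L)$, we then have $Y_1^t\subset V(p,L/100)$. This set has mass at most $\eta L/100$, which is impossible because $\eta$ is small. So (ii) also holds for large $j$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S.proof}

By Proposition \ref{P.bounds} and the inequalities $\sigma_*\le\sigma\le\sigma^*$, it suffices to prove \eqref{goal}. By Lemma \ref{L.red} we may assume that $T$ is $s$-extremal. We keep the notation of Sections \ref{S.close} and \ref{S.wet}.

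\step1 By scaling and a diagonal argument, there are $\ep_j\to0$ and smooth maps $u_j\to u_T$ on $Q^*$ with $\mu_j(Q^*)\to2000k$. Proposition \ref{P.bounds}(i) shows that the convergence is in $H^1$ and that
\begin{equation}\label{weak}
\mu_j\rightharpoonup k\,\HH^1\rest\{x_2=0\}\quad\mbox{ as measures on the closure of }Q^*.
\end{equation}
In particular $\theta_j\to0$.

Fix a small $\eta$, and with $M(\cdot)$ as in Proposition \ref{P.wet} let
\[
\delta=\min\{\eta,1/M(\eta^2)\},\qquad M=\max\{M(\eta^2),M(\delta/20),1/\eta\}.
\]
Next choose $N\ge M$ large, depending on these parameters, and finally choose $j$ large, depending on all of them. We drop the index $j$. By \eqref{weak} and $\eta<k$, a point $p$ with $|p_1|\le1$ for which $(p,\frac1{20})$ is clear satisfies $|p_2|\le1$. So all the clear points used below lie in $[-1,1]^2$.

\step2 We consider the scales $\ell=10^nM\ep$, $n\ge0$, for which $R:=N\ell\le\frac1{20}$. Let $\ell^*$ be the largest of them. Call a point $p$ {\em $\ell$-safe} if
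\begin{itemize}
\item[(a)] $(p,r)$ is clear for $\ell\le r\le R$, and
\item[(b)] $(p',r)$ is clear whenever $r\ge R$ and $|p'-p|\le5R$.
\end{itemize}
An $\ell$-safe point is $\ell$-clear. By \eqref{weak} and $\ell^*\ge1/(200N)$, every point of $[-1,1]\times\{0\}$ is $\ell^*$-safe.

For $z\in[-\frac12,\frac12]$, let $\ell(z)$ be the smallest of our scales $\ell$ for which there are $\ell$-safe points $p,q$ with
\[
p_1\in[z-3R,z-2R],\qquad q_1\in[z+2R,z+3R].
\]
We fix such a window for each $z$ and denote its interval by $I(z)$. It satisfies $4R\le L\le6R$, and hence \eqref{regime}.

\step3 We claim that
\begin{equation}\label{excess}
\mbox{if }\ell(z)>M\ep,\quad\mbox{ then }\quad\mu(I(z)\times\R)>(k+\delta)|I(z)|.
\end{equation}
Suppose not. Write $\ell=\ell(z)$, and let $y$ be given by Proposition \ref{P.wet}(ii) with $\tau=\eta^2$. Let
\[
G=\{x\in S:|x_2-y(x_1)|>\tau\ell\},
\]
so that $\mu(G)\le\tau L$. By the maximal inequality, every $z'\in I(z)$ outside a set of measure at most $C\eta L<R/10$ has the following property: for all $r>0$, the interval $I'=I(z)\cap(z'-r,z'+r)$ satisfies
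\begin{equation}\label{maximal}
\mu(G\cap(I'\times\R))\le\eta r,\qquad\int_{I'}|y'|\le r,\qquad\mu(I'\times\R)\le r/\eta.
\end{equation}
So there is such a $z'$ in each of the intervals $[z-\frac3{10}R,z-\frac2{10}R]$ and $[z+\frac2{10}R,z+\frac3{10}R]$. We show that in both cases $\tilde p=(z',y(z'))$ is $\ell/10$-safe. This will contradict the minimality of $\ell(z)$.

Let $\ell/10\le r\le R/10$. If $x\in V(\tilde p,r)$, then $x\in S$ and $|x_2-y(x_1)|>9r>\tau\ell$. Thus $V(\tilde p,r)\subset G$, and $(\tilde p,r)$ is clear by \eqref{maximal}. This is (a).

Next let $|p'-\tilde p|\le R/2$ and $R/10\le r\le R$. The strip $\{|x_1-p_1'|<r\}$ lies in $S$, so its mass is at most $(k+1)L\le60(k+1)r\le r/\eta$. If $x\in V(p',r)$, then $|x_2-y(x_1)|>R-R/2-\tau L>\tau\ell$. Hence $\mu(V(p',r))\le\mu(G)\le60\tau r\le\eta r$, and $(p',r)$ is clear.

Finally let $|p'-\tilde p|\le R/2$ and $r\ge R$. Then
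\[
|p'-p|\le\tfrac12R+\tfrac{33}{10}R+\tfrac15L\le5R,
\]
and $(p',r)$ is clear because $p$ is $\ell$-safe. This proves (b), and with it \eqref{excess}.

\step4 We next show that
\begin{equation}\label{cheap}
\mu(I(z)\times\R)\le(k+\delta)|I(z)|\quad\mbox{ for some }z.
\end{equation}
The intervals $I(z)\subset(-\frac34,\frac34)$ cover $[-\frac12,\frac12]$. By the Vitali covering lemma there is a finite disjoint subfamily $I(z_1),\dots,I(z_n)$ of total length at least $\frac13$. The rest of $(-1,1)$ consists of gaps. Above each endpoint of a gap there is a clear point with an associated scale: either an endpoint of a selected window, with scale $\ell(z_i)$, or one of the points $(\pm1,0)$, with scale $\ell^*$.

Call a gap {\em long} if its length $L'$ is at least $M$ times each of these two scales. Its two points then form an $(L'/M)$-window that satisfies \eqref{regime}. By Proposition \ref{P.wet}(i), the strip above it has mass at least $(k-\delta/20)L'$.

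The two outermost gaps are long. Any gap that is not long is shorter than $M\ell(z_i)\le M|I(z_i)|/(4N)$ for one of the two intervals next to it. So these gaps have total length at most $M/N$. If \eqref{cheap} were false, we would obtain
\[
\mu((-1,1)\times\R)\ge2k+\frac\delta3-\frac\delta{10}-\frac{kM}N\ge2k+\frac\delta{10}
\]
for $N$ large. For large $j$ this contradicts \eqref{weak}.

\step5 Take $z$ as in \eqref{cheap}. By \eqref{excess}, its window has $\ell=M\ep$. We apply Proposition \ref{P.close} with $\gamma=\eta^{1/3}$ and $t=\ep$; the hypotheses hold when $N$ and $j$ are large. Together with Lemma \ref{L.moll}(iii), this gives
\[
\sigma^*(T)\le\frac{\mu(\RI)}L+\frac{C\ell}{\eta L}+C\gamma+\frac{C\Delta}{\gamma^2\ep L}.
\]
Here $\mu(\RI)\le(k+\eta)L$ and $\ell/L\le1/N$. Moreover, for $N$ and then $j$ large,
\[
\frac\Delta{\ep L}\le\eta+6NM\theta^2+\frac{M\log(6N)}N\le2\eta.
\]
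Thus $\sigma^*(T)\le k+C\eta^{1/3}$. Letting $\eta\to0$ completes the proof of Theorem \ref{T1}. \qed

\section{Appendix: Proof of Lemma \ref{L.sharp}}

We follow the method of Jerrard and Lorent, and we use three elementary lemmas from \cite[Section 2 and Appendix]{JL}. Let $E\subset\R^2$ be bounded, open and convex. In (A) and (B) the constant depends only on the diameter of $E$.
\begin{itemize}
\item[(A)] For any set $\Sigma$, the pairs $(x,y)\in E\times E$ such that $[x,y]$ meets $\Sigma$ have measure at most $C\HH^1(\Sigma)$.
\item[(B)] If $h\ge0$ and $\alpha>0$, the pairs $(x,y)\in E\times E$ such that $\int_{[x,y]}h\,d\HH^1>\alpha$ have measure at most $C\alpha^{-1}\int_Eh$.
\item[(C)] Let $A$ be invertible, and let $x_0,x_1,x_2\in B_1$ span a triangle that contains a disc of radius $b$. Suppose that $\big||\xi_i-\xi_j|-|A(x_i-x_j)|\big|\le\alpha\le1$ for all $i,j$. Then there is an affine map $l$ with $Dl\in O(2)A$ such that $|\xi-l(x)|\le C(b,A)\alpha$ whenever $x\in B_1$ and $\big||\xi-\xi_i|-|A(x-x_i)|\big|\le\alpha$ for $i=0,1,2$.
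\end{itemize}

By scaling we may take $B=B_1$ and $\ep\le1$. Write $m_0=\mu(B)$, which we may assume positive, and $\delta=(\ep m_0)^{1/2}\le m_0^{1/2}$. Then $\int_Bd(Du)\le C\delta$. Here $o(1)$ denotes a quantity that tends to $0$ with $\eta_0$, uniformly in $u$ and $\ep$.

Let $U$ and $A=A_i$ be given by Lemma \ref{L.maj}. Then $|B\setminus U|+\HH^1(B\cap\partial U)=o(1)$, and there is an affine map $l_0$ with $Dl_0\in SO(2)A$ and
\begin{equation}\label{l0}
\|u-l_0\|^2_{H^1(B)}\le Cm_0.
\end{equation}

\step1 We invert $u$ on a large set. By \eqref{l0}, Fubini's theorem and the Sobolev inequality on circles, there is a radius $r_0=1-o(1)$ such that $|u-l_0|=o(1)$ on $\partial B_{r_0}$. By degree theory there is $r_1=1-o(1)$ such that the ellipse $E=l_0(B_{r_1})$ lies in $u(B_{r_0})\setminus u(\partial B_{r_0})$.

Let $U_0=U\cap B_{r_0}$ and $\Sigma=E\cap u(\partial U_0)\subset u(B\cap\partial U)$. Since $Du$ is bounded on $\partial U$, we have $\HH^1(\Sigma)=o(1)$. For $\xi\in E$, let $n(\xi)$ be the number of preimages of $\xi$ in $U_0$. As $\det Du\ge C^{-1}$ on $U_0$, the function $n$ is locally constant on the open set $E\setminus\Sigma$. Moreover
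\[
|\{n=0\}|\le|u(B\setminus U)|\le\int_{B\setminus U}|Du|^2=o(1),\qquad\int_En\le\int_{U_0}\det Du\le|E|+o(1).
\]
So the open set $E_1=\{\xi\in E\setminus\Sigma:n(\xi)=1\}$ satisfies $|E\setminus E_1|=o(1)$.

On $E_1$ there is a smooth inverse $v:E_1\to U_0$ of $u$, whose Jacobian is bounded above and below. Let $X=v(E_1)$. Since $|E_1|=\int_X\det Du\le|X|\det A+C\delta$, we have $|B\setminus X|=o(1)$. The function $h=d(Du)\circ v$, extended by zero to $E$, satisfies $\int_Eh\le C\delta$.

\step2 For a large constant $N$, call a pair $(x,y)\in X\times X$ {\em good} if $[x,y]$ misses $\partial U$, $[u(x),u(y)]$ misses $\Sigma$, and
\[
\int_{[x,y]}d(Du)\,d\HH^1+\int_{[u(x),u(y)]}h\,d\HH^1\le N\delta.
\]
Apply (A) and (B) in $B$ and in $E$, and use the bounds on the Jacobian of $v$. We find that the pairs in $B\times B$ that are not good have measure at most $C/N+o(1)$.

For a good pair, $[x,y]\subset U$ and $[u(x),u(y)]\subset E_1$. Integrating $Du$ along the first segment and $A\,Dv$ along the second gives
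\[
|u(x)-u(y)|\le|A(x-y)|+CN\delta,\qquad|A(x-y)|\le|u(x)-u(y)|+CN\delta.
\]

\step3 Fix three small discs centered at the vertices of an equilateral triangle in $B$. Choose $N$ large and then $\eta_0$ small. By Fubini's theorem and \eqref{l0}, there are points $x_0,x_1,x_2$, one in each disc, with the following properties: any two of them form a good pair; each forms a good pair with every $x\in B$ outside a set of measure $|B|/300$; and $|u(x_i)-l_0(x_i)|=o(1)$.

Now (C), with $\xi_i=u(x_i)$, gives an affine map $l_B$ with $Dl_B\in O(2)A$ that satisfies \eqref{sharp1}. Since $|l_B(x_i)-l_0(x_i)|=o(1)$ for $i=0,1,2$, in fact $Dl_B\in SO(2)A$. Finally, by \eqref{sharp1} and \eqref{l0}, the affine map $l_B-l_0$ has $L^2$ norm at most $Cm_0^{1/2}$ on a set of measure at least $|B|/2$. Hence $\|l_B-l_0\|^2_{H^1(B)}\le Cm_0$, and \eqref{sharp2} follows from \eqref{l0}. \qed

\end{document}
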